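# Coulomb's law for arbitrary holes in liquid dimer models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ciucu's electrostatic conjecture for holes of arbitrary shape and charge, on every periodic planar bipartite graph in the liquid phase. The correlation of well separated holes is asymptotic to the product of their individual correlations times $\prod|z_j-z_k|^{q_jq_k/2}$, uniformly in their positions. We determine when the constant is nonzero and evaluate it for triangular holes in lozenge tilings. We also show that the mean dimer flow is the electric field, that the mean height is a sum of helicoids, and that the height fluctuations have the moments of the Gaussian free field.

## 1. Introduction

### Setting

Let $\Gamma$ be a connected $\mathbb Z^2$-periodic planar bipartite graph with periodic edge weights $\nu>0$. Put $T_N=\Gamma/N\mathbb Z^2$. We assume that $T_1$ is finite, with equally many black and white vertices. Write $Z(\cdot)$ for the weighted number of perfect matchings, and $Z_N=Z(T_N)$.

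Let $K(w,b)=\pm\nu(wb)$ be a periodic Kasteleyn matrix. On functions with $f(b+x)=e^{ik\cdot x}f(b)$ it acts by a finite matrix $\hat K(k)$. Put $P=\det\hat K$. We assume that the model is *liquid*. As described by Kenyon, Okounkov and Sheffield [KOS], this means that the zero set of $P$ in $(\mathbb R/2\pi\mathbb Z)^2$ consists of either

- **(a)** two points $\pm k_0$, at which $dP:\mathbb R^2\to\mathbb C$ is bijective, or
- **(b)** one point $k_0=-k_0$, at which $dP=0$ and the Hessian is definite.

Let $\xi\in\mathbb C^2\setminus\{0\}$ be a root of the lowest-order Taylor term of $P$ at $k_0$. Then $x\mapsto\xi\cdot x$ is an isomorphism $\mathbb R^2\to\mathbb C$. After replacing $(k_0,\xi)$ by $(-k_0,\bar\xi)$ if necessary, it preserves orientation. **We draw $\Gamma$ using this map** and identify vertices with complex numbers. The period lattice is $\Lambda\subset\mathbb C$. For the uniform hexagonal and square lattices this is the usual drawing.

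A *hole* is any finite set $Q$ of vertices. Its *charge* $q(Q)$ is its number of black vertices minus its number of white vertices. Let $p(e)$ be the probability of the edge $e$ in the model without holes. The model is *nondegenerate* if $p(e)>0$ for all $e$.

### Previous work

Fisher and Stephenson [FS] conjectured in 1963 that the correlation of two monomers on $\mathbb Z^2$ is asymptotic to $c\,r^{-1/2}$ in every direction. Hartwig [H] treated the diagonal direction. Ciucu [C3] conjectured that arbitrary holes interact like two-dimensional electric charges. The main known cases are these.

- On the hexagonal lattice, Ciucu [C1, C2] proved the law for large families of holes built from triangles, with all but at most one charge even. Gilmore [G] treated further special arrangements.
- For linear strings of triangles of side two, Ciucu [C4] proved that the mean tile orientation converges to the electric field, and the mean height to a sum of helicoids.
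- On the square lattice, Ciucu [C5] allowed arbitrary charges lying on one diagonal.
- Dubédat [D] proved the Fisher–Stephenson conjecture and its multi-monomer version. His theorem concerns unit holes on the square lattice and other isoradial graphs of Temperleyan type. This class does not contain the hexagonal lattice.
- Ciucu [C6] extended the law, for a restricted class of gaps, to periodic graphs in case (a).

The general statement is still presented as a conjecture in [C8].

### Results

For distinct points $z_1,\dots,z_n\in\Lambda$ put $R=\min_{j\ne k}|z_j-z_k|$.

**Theorem 1 (Coulomb's law).** *There is a translation-invariant function $\omega\ge0$ on holes with the following properties.*

1. *If $q(Q)=0$, then $Z(T_N\setminus Q)/Z_N\to\omega(Q)$.*
2. *For any holes $Q_1,\dots,Q_n$ with charges $q_j$, and any $\varepsilon>0$,*
$$\omega\Big(\bigcup_j(Q_j+z_j)\Big)=\Big(\prod_j\omega(Q_j)+O(R^{-1+\varepsilon})\Big)\prod_{j<k}|z_j-z_k|^{q_jq_k/2}$$
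*as $R\to\infty$, uniformly in the $z_j$.*
3. *Every integer is the charge of a hole with $\omega>0$. If the model is nondegenerate, then $\omega(Q)>0$ if and only if $\Gamma\setminus Q$ has a perfect matching.*

The distances need not be comparable, and the total charge need not vanish. Applying part 2 to neutral pairs and triples shows that $\omega$ is unique up to a factor $\lambda^{q(Q)}$. Ciucu defines non-neutral correlations by sending compensating holes to infinity. By part 2, this produces $\omega$ up to a factor depending only on the total charge.

**Corollary 2 (Fisher–Stephenson on every lattice).** *In every nondegenerate liquid model, single vertices have $\omega>0$, and*
$$\omega(\{b,w\})\sim\omega(\{b\})\,\omega(\{w\})\,|b-w|^{-1/2}.$$

If $\omega(Q)>0$, there is a probability measure $\mu_Q$ on perfect matchings $\mathfrak m$ of $\Gamma\setminus Q$ such that
$$\mu_Q(e_1,\dots,e_m\in\mathfrak m)=\frac{\omega(Q\cup e_1\cup\dots\cup e_m)}{\omega(Q)}\prod_i\nu(e_i)\tag{1.1}$$
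for disjoint edges of $\Gamma\setminus Q$ (see Section 7). This is the measure studied in [C4].

For a function $J$ on edges and a dual path $\gamma$, let $\int_\gamma J=\sum\pm J(e)$. The sum is over the crossed edges, with sign $+$ when the white endpoint is on the left. The height increment along $\gamma$ is $\int_\gamma(1_{\mathfrak m}-p)$. The height is multivalued, but the centred height $\bar h$ is single-valued.

**Theorem 3 (the field).** *Let $\omega(Q_j)>0$ for all $j$, and let $Q=\bigcup(Q_j+z_j)$ with $R$ large.*

1. *There is a periodic function $\vartheta$ on edges, independent of the holes, such that for $e=wb$ at large distance $d$ from $\{z_j\}$,*
$$\mu_Q(e\in\mathfrak m)=p(e)+\operatorname{Re}\Big(\vartheta(e)\sum_j\frac{q_j}{2(w-z_j)}\Big)+O(d^{-2+\varepsilon}).$$

*Now let $L\to\infty$ and $z_j/L\to\zeta_j$, with the $\zeta_j$ distinct.*

2. *If $\gamma$ is a smooth arc avoiding the $\zeta_j$, the mean height increment along $L\gamma$ tends to $\sum_j\frac{q_j}{2\pi}\int_\gamma d\arg(z-\zeta_j)$.*
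3. *For distinct points $x_1,y_1,\dots,x_m,y_m$ different from the $\zeta_j$, the moment $\mathbb E\prod_i(\bar h(Lx_i)-\bar h(Ly_i))$ tends to that of the Gaussian free field with covariance $-\frac1{2\pi^2}\log|x-y|$.*

For lozenge tilings, take unit triangles of side one, colour the right-pointing ones black, and normalize $\omega$ to be equal on the two kinds of unit triangle. Part 1 then says that the mean orientation of the lozenge covering $w$ is
$$\frac3{4\pi}\sum_jq_j\frac{w-z_j}{|w-z_j|^2}+O(d^{-2+\varepsilon}).\tag{1.2}$$
This is the main theorem of [C4], now for all holes with tileable complement.

**Theorem 4 (the constants).** *For lozenge tilings, a triangular hole $\triangle_k$ of side $k$ has*
$$\omega(\triangle_k)=3^{k^2/8}(2\pi)^{-k/2}\,\mathsf G(1+k/2)^2,$$
*where $\mathsf G$ is the Barnes function.*

For even $k$ these constants go back to [C2]. Ciucu and Fischer [CF] conjectured the law for all triangles with explicit constants.

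### Method

As in [FS, D], we represent a hole by deleted vertices and a line of sign changes in $K$. As in [D] (see also [C7]), we study how the determinant changes when one hole moves by one step. On a general graph the one-hole problem has no explicit solution. Three arguments replace it.

- An additivity argument for a Fredholm index produces an invertible signed model of a hole of each charge (Section 4).
- The force on a hole is linear in the field of the others, with an unknown coefficient. The forces must sum to zero, and this determines every coefficient from one $2\times2$ determinant (Sections 5 and 6).
- A comparison of signed and unsigned counts, followed by a gluing of height functions, shows that the constants are positive (Sections 6 and 8).

We write $\langle x\rangle=1+|x|$, and $A\lesssim B$ for $A\le CB$. The number $\varepsilon>0$ is arbitrarily small and may change from line to line.

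## 2. The model without holes

We use Kasteleyn's theorem on the torus in the following form (see [KOS, §3]). Suppose the signs around each face of length $2l$ multiply to $(-1)^{l+1}$. Fix two dual cycles generating the homology, called seams. Then matchings that cross the seams with the same parities have the same sign in the determinant.

Let $K_{N,\theta}$ be the matrix of $T_N$ twisted by phases $\theta\in\mathbb R^2$ along seams far from the origin. Then
$$|\det K_{N,\theta}|=\prod_k|P(k)|\le Z_N,\qquad \max_{\theta\in\{0,\pi\}^2}|\det K_{N,\theta}|\ge Z_N/4,\tag{2.1}$$
where $k$ runs over the grid $(\theta+2\pi\mathbb Z^2)/N$ modulo $2\pi$. Let $K^{-1}$ be the inverse Fourier transform of $\hat K^{-1}$, so that $p(wb)=K(w,b)K^{-1}(b,w)$.

**Lemma 2.1.** *There are bounded complex functions $u,u'$ on black vertices and $v,v'$ on white vertices such that, with $z$ the position function,*
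$$Ku=K(zu+u')=0,\qquad K^Tv=K^T(zv+v')=0,\tag{2.2}$$
$$K^{-1}(b,w)=\operatorname{Re}\frac{u(b)v(w)}{b-w}+O(|b-w|^{-2}).\tag{2.3}$$
*Translation by $x\in\mathbb Z^2$ multiplies $u$ by $e^{ik_0\cdot x}$ and $v$ by $e^{-ik_0\cdot x}$. Neither $u$ nor $v$ is a constant multiple of a real function.*

In case (a), formula (2.3) is from [KOS].

*Proof.* We first show that $\hat K(k_0)$ has corank two in case (b). The corank is at most two, since $P$ vanishes to second order. Suppose it is one, so that $\operatorname{adj}\hat K(k_0)=u_0v_0^T\neq0$.

For an edge $e$ of $T_1$ put $\partial_e=\nu(e)\,\partial/\partial\nu(e)$. Since $|\partial_e\det K_{N,\theta}|\le N^2Z_N$, (2.1) gives a grid with $|N^{-2}\sum_k\partial_eP(k)/P(k)|\le4$. If the real number $\partial_eP(k_0)$ were nonzero, the real part of the summand would have constant sign and size $\asymp|k-k_0|^{-2}$ near $k_0$, and these sums would diverge. Hence $\partial_eP(k_0)=0$ for all $e$. That is, no edge joins $\operatorname{supp}u_0$ to $\operatorname{supp}v_0$.

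The edges meeting these two supports therefore form disjoint subgraphs of the torus. Disjoint cycles have zero intersection number, so the cycles of one of the subgraphs span a subgroup of rank at most one in homology. Along a line of values of $k$ through $k_0$, the extra phases on that subgraph can be removed by rescaling rows and columns. So $P$ vanishes on a line, a contradiction.

Now let $\ell$ be a nonzero linear form with $\ell(\xi)=0$. We claim that in both cases the singular part of $\hat K^{-1}$ is $u_0v_0^T/\ell(k-k_0)$, for some vectors $u_0,v_0$, plus its image under the symmetry $\hat K(-k)=\overline{\hat K(k)}$. Moreover
$$\hat K(k_0)u_0=0,\qquad \partial_\xi\hat K(k_0)u_0\in\operatorname{range}\hat K(k_0),\tag{2.4}$$
and the transposed statements hold for $v_0$.

In case (a) this is Cramer's rule together with $\partial_\xi P(k_0)=0$. In case (b), the Schur complement on the two-dimensional kernel is $iA(k-k_0)+O(|k-k_0|^2)$, where $A$ is real and linear and $\det A$ is proportional to $\ell\bar\ell$. Thus $A^{-1}=B/\ell+\bar B/\bar\ell$ with $B$ proportional to $\operatorname{adj}A(\xi)$. So $B$ has rank one and $A(\xi)B=BA(\xi)=0$. This proves the claim.

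The derivatives of order $j$ of the remainder are $O(|k\mp k_0|^{-j})$. A dyadic decomposition shows that its Fourier coefficients are $O(|x|^{-2})$. The Fourier transform of $1/\ell$ is a nonzero multiple of $1/(\xi\cdot x)$. Extending $u_0,v_0$ quasi-periodically and rescaling gives (2.3).

By (2.4), $\hat K(k_0+t\xi)(u_0+tu_1)=O(t^2)$ for some $u_1$. Differentiating $e^{i(k_0+t\xi)\cdot x}(u_0+tu_1)$ at $t=0$ gives (2.2) for $u$, and likewise for $v$. Finally, $u$ and $\bar u$ are linearly independent: in case (a) they have different multipliers, and in case (b) $A^{-1}$ has rank two. The same holds for $v$. ∎

**Lemma 2.2.** *Let $f$ be real with $Kf=0$. If $f(b)=o(|b|)$, then $f=\operatorname{Re}(cu)$ for some $c\in\mathbb C$. If $f(b)\to0$, then $f=0$.*

*Proof.* Let $\eta$ be a smooth cutoff at scale $L$. Then $\eta f=K^{-1}K(\eta f)$, and $K(\eta f)$ is supported at distance $\asymp L$ from the origin. Its $\ell^1$ norm is $o(L^2)$ in the first case and $o(L)$ in the second. For fixed $b$, (2.3) gives $f(b)=\operatorname{Re}(c_Lu(b))+o(1)$, respectively $f(b)=o(1)$. ∎

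**Lemma 2.3.** *If $M$ has finitely many nonzero entries and $\theta\in\{0,\pi\}^2$, then*
$$\det(K_{N,\theta}+M)=\det(I+K^{-1}M)\det K_{N,\theta}+o(Z_N).$$
*The same holds if a finite identity block is appended to $K$.*

*Proof.* Near the origin, $K_{N,\theta}^{-1}$ is a Riemann sum for $K^{-1}$. Call a grid point exceptional if it lies within $1/N$ of a zero of $P$. There is at most one for each zero. The sum over the other points converges to $K^{-1}$, because $\hat K^{-1}=O(|k\mp k_0|^{-1})$.

Suppose there are exceptional points. By symmetry they lie at a common distance $s/N^2$ from the zeros. Up to $o(1)$, they add to the inverse a matrix of rank at most two with entries $O(1/s)$. So, apart from $o(Z_N)$, the error in the lemma is
$$O(s^{-1}+s^{-2})\,|\det K_{N,\theta}|.$$
This is $o(Z_N)$ if $s\to\infty$.

Consider a subsequence on which $s$ is bounded. Let $\Pi$ be the product of $|P|$ over the non-exceptional points. Then $|\det K_{N,\theta}|\asymp\Pi s^2N^{-4}$, so the error is $O(\Pi N^{-4})$. By continuity this also holds when $s=0$.

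Shift the grid by $(t/N^2,0)$, with $t$ large and fixed. This changes $\log\Pi$ by $o(1)$, since $\partial_1\log|P|$ is $O(|k\mp k_0|^{-1})$ and has integral zero. Applying (2.1) to the shifted grid gives $\limsup\Pi N^{-4}/Z_N\lesssim t^{-2}$. Let $t\to\infty$. ∎

## 3. Defects

A *defect* $D=(Q,\Phi)$ consists of a hole $Q$ and a finite set $\Phi$ of faces. Its charge is $q(Q)$. We build a matrix $K_D$ in two steps.

1. Multiply $K$ by edge signs $\sigma$ whose product around a face is $-1$ exactly for the faces in $\Phi$.
2. Attach to each vertex of $Q$ a new pendant vertex of the opposite colour, with matrix entry $1$.

The result is unique up to *gauge*, meaning sign changes of rows and columns. In estimates, a pendant vertex has the position of its neighbour.

Pendant edges are forced, so they effectively delete $Q$. Drawing a pendant edge in a face lengthens that face by two. Choose, periodically, a face at every vertex, and let $\Phi_Q$ be the sum modulo two of the faces chosen for the vertices of $Q$. Then $D_Q=(Q,\Phi_Q)$ satisfies Kasteleyn's sign condition.

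Call $D$ and $D'$ *comparable* if they have the same charge and the same parity of $|\Phi|$. In that case we can append identity blocks, identify the extra indices, and choose gauges so that
$$K_{D'}=K_D+M$$
with $M$ finitely supported. Other choices act by finitely supported signed permutations and do not affect absolute values of determinants. If $D$ is comparable to the empty defect, write $K_D=K+M$ and put
$$\tau(D)=|\det(I+K^{-1}M)|.$$

**Lemma 3.1.** *If $q(Q)=0$, then $Z(T_N\setminus Q)/Z_N\to\tau(D_Q)$. Moreover $\tau(Q,\Phi)\le\tau(D_Q)$ whenever $|\Phi|$ is even.*

*Proof.* Let $D=(Q,\Phi)$. For $h\in(\mathbb Z/2)^2$, let $W_h(D)$ be the sum of the terms of the toroidal determinant with crossing parities $h$. Lemma 2.3 and Fourier inversion in $\theta$ give
$$W_h(D)=\det(I+K^{-1}M)\,W_h(\emptyset)+o(Z_N).$$
Since $\sum_h|W_h(\emptyset)|=Z_N$, we get $\sum_h|W_h(D)|/Z_N\to\tau(D)$. Finally $\sum_h|W_h(D)|\le Z(T_N\setminus Q)$, with equality for $D=D_Q$ by Kasteleyn's theorem. ∎

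An *exponent* for $D$ is a number $\alpha\in\frac12\mathbb Z$ with $2\alpha\equiv|\Phi|\pmod2$. Given $\alpha$, a real function on black vertices is *small* if it is $O(\langle b\rangle^{\alpha-\gamma})$ for some $\gamma>0$. A real function on white vertices is *small* if it is $O(\langle w\rangle^{-\alpha-\gamma})$ for some $\gamma>0$.

Let $\mathcal N$ and $\mathcal N'$ be the spaces of small solutions of $K_Df=0$ and $K_D^T\psi=0$. Call $(D,\alpha)$ **regular** if $\mathcal N=\mathcal N'=0$. By Lemma 2.2, $(\emptyset,0)$ is regular. Exchanging the colours replaces $\alpha$ by $-\alpha$, so every statement below has a transposed version.

## 4. Green kernels

Fix pairs $(D_j,\alpha_j)$, $1\le j\le n$. For $R$ large let $D=\bigcup(D_j+z_j)$, with exponent $\sum\alpha_j$. If $n=1$, set $R=\infty$. Constants may depend on the pairs and on $\varepsilon$, but not on the $z_j$. Put
$$g(z)=\prod_j(z-z_j)^{\alpha_j},\qquad\rho(x)=\prod_j\langle x-z_j\rangle^{\alpha_j},\qquad d(x)=\min_j\langle x-z_j\rangle.$$
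Write $\tilde f=f/\rho$ for functions and $\tilde T(x,y)=T(x,y)\rho(y)/\rho(x)$ for kernels. We repeatedly use
$$\sum_xd(x)^{-2-\varepsilon}\lesssim1,\qquad d(x)+|x-y|\ge\max\{d(x),d(y),\langle x-y\rangle\}.\tag{4.1}$$

Surround each $z_j$ by a *core*, a disc of large fixed radius containing the defect well inside it. Up to gauge, outside the cores $\sigma=-1$ exactly on the edges that cross the branch cuts of $g$ an odd number of times. So a function $F$ with $F/g$ meromorphic can be evaluated at vertices in such a way that multiplication by $\sigma$ performs analytic continuation along edges. Define
$$\mathcal LF(b)=\operatorname{Re}\big(u(b)F(b)+u'(b)F'(b)\big)$$
outside the cores, and $\mathcal LF=0$ inside them. By (2.2), Taylor's formula and Cauchy's estimates,
$$|K_D\mathcal LF(w)|\lesssim d(w)^{-2}\sup_{|z-w|\le d(w)/10}|F(z)|.\tag{4.2}$$
Near the boundary of a core this holds because $d(w)\lesssim1$.

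**Lemma 4.1 (approximate inverses).** *There are kernels $S,S'$ with $K_DS=I+E$ and $S'K_D=I+E'$, where $|\tilde S(b,w)|+|\tilde S'(b,w)|\lesssim\langle b-w\rangle^{-1}$ and*
$$|\tilde E(w',w)|\lesssim\frac{d(w')^{-2}}{d(w)+|w-w'|},\qquad|\tilde E'(b,b')|\lesssim\frac{d(b')^{-2}}{d(b)+|b-b'|}.$$

*Proof.* If $d(w)$ is below a large constant, set $S(\cdot,w)=0$. Otherwise use a gauge in which $\sigma=1$ on the disc $|z-w|\le d(w)/2$, and put
$$F_w(z)=\frac{v(w)g(z)}{g(w)(z-w)},\qquad F_w^0(z)=\frac{v(w)}{z-w}.$$
Let $\eta$ be a smooth cutoff equal to $1$ for $|z-w|\le d(w)/4$ and to $0$ for $|z-w|\ge d(w)/3$. Define
$$S(\cdot,w)=\eta\,\big(K^{-1}(\cdot,w)+\mathcal L[F_w-F_w^0]\big)+(1-\eta)\,\mathcal LF_w.\tag{4.3}$$

On the disc, $F_w-F_w^0$ is holomorphic and $O(1/d(w))$. This gives the bound on $\tilde S$. By (4.2), $K_D$ maps the first bracket to $\delta_w+O(d(w)^{-3})$.

Where $\eta$ varies, the two glued expressions differ by $O(d(w)^{-2})$, by (2.3). So the cutoff also contributes $O(d(w)^{-3})$.

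If $|w'-w|\ge d(w)/5$, then $d(w')\le6|w'-w|$. Hence (4.2) bounds $K_D\mathcal LF_w(w')$ by a constant times $\rho(w')\rho(w)^{-1}d(w')^{-2}|w'-w|^{-1}$. This proves the bound on $\tilde E$.

To construct $S'$, exchange the colours and replace $g$ by $1/g$. ∎

If $f$ is small and $K_Df$ is finitely supported, summation by parts gives
$$f=S'K_Df-E'f,\tag{4.4}$$
since the boundary terms at radius $L$ are $O(L\cdot L^{-1}\cdot L^{-\gamma})$. In particular $\tilde f(b)=O(1/|b|)$ at infinity.

**Lemma 4.2.** *For any pair $(D,\alpha)$, the spaces $\mathcal N$ and $\mathcal N'$ are finite-dimensional. If $\mathcal N'=0$, then $K_Df=\delta_w$ has a small solution for every $w$.*

*Proof.* Take $n=1$. Let $X_s$ be the Banach space with norm $\sup d^s|f|$. The column $\tilde E'(\cdot,b')$ has $X_{1/2}$-norm $O(d(b')^{-2})$. The column $\tilde E(\cdot,w)$ has $X_{3/2}$-norm $O(d(w)^{-1})$. Since $\sum d^{-5/2}<\infty$, the operators $\tilde E'$ on $X_{1/2}$ and $\tilde E$ on $X_{3/2}$ are norm-convergent sums of rank-one operators. Hence they are compact. By (4.4), $\mathcal N$ is finite-dimensional, and by symmetry so is $\mathcal N'$.

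The operator $\tilde S$ maps $X_{3/2}$ to $X_{1/2}$. So $V=X_{3/2}\cap\tilde K_DX_{1/2}$ contains $(I+\tilde E)X_{3/2}$, which is closed and of finite codimension. Thus $V$ is closed.

Let $\lambda$ be a continuous functional vanishing on $V$. Then
$$\lambda(h)=-\lambda(\tilde Eh)=\sum_w\psi(w)h(w),\qquad\psi(w)=-\lambda(\tilde E(\cdot,w))=O(1/d(w)).$$
Testing on $\tilde K_D\delta_b$ shows that $\psi/\rho\in\mathcal N'$. So $\lambda=0$ and $V=X_{3/2}$. ∎

For a regular pair, let $G_D(\cdot,w)$ be the unique small solution of $K_Df=\delta_w$. Summation by parts shows that $G_D^T$ is the corresponding kernel for $K_D^T$.

**Proposition 4.3.** *If every $(D_j,\alpha_j)$ is regular, then for $R$ large $D$ is regular and*
$$|\tilde G_D(b,w)|\lesssim\langle b-w\rangle^{-1+\varepsilon}.\tag{4.5}$$

*Proof.* Let $f$ be small with $\tilde K_D\tilde f=t\delta_w$. Put $\|f\|=\sup_b\langle b-w\rangle^{1-\varepsilon}|\tilde f(b)|$, which is finite by (4.4). We claim that $\|f\|\lesssim|t|$ for $R$ large.

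By (4.1),
$$|\tilde E'(b,b')|\lesssim d(b)^{-\varepsilon/2}\,d(b')^{-2-\varepsilon/2}\,\langle b-b'\rangle^{-1+\varepsilon}.$$
Since $\langle b-w\rangle\le\langle b-b'\rangle\langle b'-w\rangle$, identity (4.4) gives
$$\langle b-w\rangle^{1-\varepsilon}|\tilde f(b)|\lesssim|t|+d(b)^{-\varepsilon/2}\|f\|.\tag{4.6}$$

Suppose the claim fails along a sequence with $R\to\infty$, $\|f\|=1$ and $t\to0$. By (4.6), the supremum is nearly attained within bounded distance of some $z_j$. Pass to a subsequence with $j$ fixed, translate $z_j$ to $0$, and choose gauges with $K_D=K_{D_j}$ on growing discs. We may assume that $w$ is constant or tends to infinity.

In both cases $\langle b-w\rangle/\langle w\rangle$ has a pointwise limit bounded away from zero. So a subsequence of $\langle w\rangle^{1-\varepsilon}\tilde f$ converges pointwise to a nonzero function annihilated by $\tilde K_{D_j}$. By (4.6) this limit is $O(\langle b\rangle^{-\varepsilon/2})$. That contradicts the regularity of $D_j$ and proves the claim.

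Taking $t=0$ gives $\mathcal N=0$, and by symmetry $\mathcal N'=0$. Lemma 4.2, applied to $D$ as a single defect, provides $G_D$. Taking $t=1$ gives (4.5). ∎

It follows that
$$f=G_DK_Df\quad\text{whenever $f$ is small and }\tilde K_D\tilde f=O(\langle w\rangle^{-2}).\tag{4.7}$$
Indeed, by (4.5) the right side converges and is small, and both sides have the same image under $K_D$.

**Proposition 4.4.** *For every $\alpha\in\frac12\mathbb Z$ there is a regular pair $(D,\alpha)$. Every regular pair satisfies $q(D)=2\alpha$.*

*Proof.* *Existence.* Start with any pair of exponent $\alpha$. If $0\ne f\in\mathcal N$, then $f(b)\ne0$ at some vertex $b$ of $\Gamma\setminus Q$. Adding $b$ to $Q$ lowers $\dim\mathcal N$ by one.

It does not change $\mathcal N'$. Indeed, if $\psi$ is small and $K_D^T\psi=c\delta_b$, summation by parts against $f$ gives $cf(b)=0$. Repeating this step, and its transpose, yields a regular pair.

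*The charge depends only on $\alpha$.* Regard $K_D$ as a map from small functions with finitely supported image to finitely supported functions. For a regular pair this map is bijective. For fixed $\alpha$, changing $\Phi$ is a finite-rank perturbation. Adding a black vertex to $Q$ lowers the index by one, and adding a white vertex raises it by one. So all regular pairs of exponent $\alpha$ have the same charge $q(\alpha)$.

By Proposition 4.3, $q(\alpha+\alpha')=q(\alpha)+q(\alpha')$. It remains to show that $q(1)=2$.

*An example.* Choose $b_1,b_2$ with $u(b_1),u(b_2)$ linearly independent over $\mathbb R$. Choose $w_1,w_2$ likewise for $v$. We claim that $(\{b_1,b_2\},\emptyset)$ is regular with exponent $1$.

By Lemma 2.2, an element of $\mathcal N$ has the form $\operatorname{Re}(cu)$. It vanishes at $b_1$ and $b_2$, so it is zero.

By the transposed lemma, an element of $\mathcal N'$ is $\sum_ic_iK^{-1}(b_i,\cdot)$, where the $-c_i$ are its pendant values. It is $o(1/|w|)$. Evaluating (2.3) at distant translates of the pair $w_1,w_2$ gives $\sum c_iu(b_i)=0$. So $c_1=c_2=0$. ∎

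**From now on all defects satisfy $|\Phi|\equiv q\pmod 2$ and have exponent $q/2$.** Fix a regular defect $D^q$ of each charge $q$, with
$$D^0=\emptyset,\qquad D^2=(\{b_1,b_2\},\emptyset),\qquad D^{-2}=(\{w_1,w_2\},\emptyset).$$

If $D$ is regular and $K_{D'}=K_D+M$, put
$$r(D'|D)=|\det(I+G_DM)|.$$
The factorization $K_{D'}=K_D(I+G_DM)$ and its transpose show that $r(D'|D)>0$ exactly when $D'$ is regular. For neutral defects,
$$\tau(D')=\tau(D)\,r(D'|D).\tag{4.8}$$
This follows from $K^{-1}K_{D'}=(K^{-1}K_D)(G_DK_{D'})$, since each factor is the identity plus an operator of finite rank.

## 5. Response of one defect to the others

**Proposition 5.1.** *Let all $D_j$ be regular and $z_1=0$. Put*
$$R_1=\min_{k>1}|z_k|,\qquad a=\sum_{k>1}\frac{q_k}{2(z_1-z_k)}.$$
*Use a gauge in which $K_D=K_{D_1}$ on $|z|\le R_1/2$. Then for fixed $b,w$ and $R$ large,*
$$G_D(b,w)=G_{D_1}(b,w)+\operatorname{Re}\big(a\,B(b,w)\big)+O(R_1^{-2+\varepsilon}),$$
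*where $B(b,w)$ depends only on $D_1$, $b$ and $w$.*

*Proof.* Write $\alpha=\alpha_1$ and $G_1=G_{D_1}$. Steps 1 and 2 concern $D_1$ alone.

*Step 1: for some $c\in\mathbb C$,*
$$A_1:=G_1(\cdot,w)-\mathcal L[cz^{\alpha-1}]=O(\langle x\rangle^{\alpha-2+\varepsilon}).$$
By (4.4), for a black vertex $x$,
$$G_1(x,w)=S'(x,w)-\sum_{b'}E'(x,b')G_1(b',w),\qquad G_1(b',w)=O(\langle b'\rangle^{\alpha-1}).$$
Let $|x|$ be large. The terms with $|b'|>|x|/3$ contribute $O(|x|^{\alpha-2})$.

On $|\zeta|\le|x|/2$, the function $S'(x,\cdot)$ is obtained by applying the white analogue of $\mathcal L$ to
$$\frac{u(x)x^\alpha\zeta^{-\alpha}}{x-\zeta}=t\,\zeta^{-\alpha}+t\,\frac{\zeta^{1-\alpha}}{x-\zeta},\qquad t=u(x)x^{\alpha-1}.$$
By (4.2), the second term contributes $O(|x|^{\alpha-2}\langle b'\rangle^{-\alpha-1})$ to $E'(x,b')$. Hence it contributes $O(|x|^{\alpha-2}\log|x|)$ to $G_1(x,w)$.

The first term contributes $O(|t|\langle b'\rangle^{-\alpha-2})$ to $E'(x,b')$, and it depends on $x$ only through $t$, real-linearly. Extending its sum to all $b'$ costs $O(|x|^{\alpha-2})$. So its total contribution is $\operatorname{Re}(ct)+O(|x|^{\alpha-2})$ for a constant $c$. This proves Step 1.

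*Step 2.* Put $A_2=-G_1K_{D_1}\mathcal L[ca\,z^\alpha]$. By (4.2) and (4.5), $A_2=O(|a|\langle x\rangle^{\alpha-1+\varepsilon})$. The function $\phi_a=\mathcal L[ca\,z^\alpha]+A_2$ is real-linear in $a$, and $K_{D_1}\phi_a=0$.

*Step 3.* Let $H(z)=\prod_{k>1}(1-z/z_k)^{\alpha_k}$. On $|z|\le R_1/2$ we have $H=1+az+O(|z|^2/R_1^2)$, and $|a|\lesssim1/R_1$. Rescale $\rho$ by a constant so that $\rho\asymp\langle x\rangle^\alpha$ there. Let $\eta$ be a smooth cutoff equal to $1$ on $|z|\le R_1/5$ and to $0$ on $|z|\ge R_1/4$. Define the small function
$$f=\mathcal L[cz^{\alpha-1}H]+\eta\,(A_1+A_2).$$
Where $\eta=1$, it equals
$$G_1(\cdot,w)+\phi_a+\mathcal L[cz^{\alpha-1}(H-1-az)].\tag{5.1}$$
Where $\eta$ varies, $\tilde A_1$ and $\tilde A_2$ are $O(R_1^{-2+\varepsilon})$. So by (4.2), the error $h=K_Df-\delta_w$ satisfies
$$|\tilde h(w')|\lesssim\begin{cases}R_1^{-2+\varepsilon}\langle w'\rangle^{-1},&|w'|\le R_1/3,\\ d(w')^{-2}|w'|^{-1},&|w'|>R_1/3.\end{cases}$$
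By (4.7), $G_D(\cdot,w)=f-G_Dh$. By (4.5) and (4.1),
$$|G_Dh(b)|\lesssim\sum_{w'}\langle w'\rangle^{-1+\varepsilon}|\tilde h(w')|\lesssim R_1^{-2+2\varepsilon}.$$
Evaluating (5.1) at $b$ finishes the proof. ∎

## 6. Coulomb's law

Let $\sum q_j=0$. For $R$ large put
$$T(z)=\log\tau\Big(\bigcup_j(D^{q_j}+z_j)\Big),\qquad U(z)=\sum_{j<k}\frac{q_jq_k}2\log|z_j-z_k|.$$
The union is regular by Proposition 4.3, so $T$ is finite. Let $R_j=\min_{k\ne j}|z_j-z_k|$.

### The force

Fix $y\in\Lambda$. Moving $z_j$ to $z_j+y$ adds to the matrix a finite matrix $M$ that depends only on $q_j$ and $y$. Since $D^{q_j}+y$ is regular, $\det(I+G_{D^{q_j}}M)\neq0$. So by (4.8) and Proposition 5.1, the move changes $T$ by
$$m_{q_j}+\operatorname{Re}\Big(\lambda_{q_j}\sum_{k\ne j}\frac{q_k}{z_j-z_k}\Big)+O(R_j^{-2+\varepsilon}),\tag{6.1}$$
where $m_q\in\mathbb R$ and $\lambda_q\in\mathbb C$ depend only on $q$ and $y$.

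**Lemma 6.1.** *We have $m_q=0$ and $\lambda_q=qy/2$.*

*Proof.* Moving all the defects by $y$, one after another, does not change $T$. Therefore
$$\sum_jm_{q_j}+\operatorname{Re}\sum_{j<k}\frac{\lambda_{q_j}q_k-\lambda_{q_k}q_j}{z_j-z_k}=O(R^{-2+\varepsilon}).$$
Dilating the configuration shows that each of the two terms on the left vanishes. The first gives $m_q=qm_1$.

By homogeneity and continuity, the second vanishes for all distinct complex $z_j$. Letting $z_1\to z_2$ gives $\lambda_{q_1}q_2=\lambda_{q_2}q_1$. Any two charges belong to a neutral triple, so $\lambda_q=q\lambda_1$.

Now take the charges $(2,-2)$ at $(z,0)$. By a Schur complement and (2.3),
$$\tau=\big|\det[K^{-1}(b_i+z,w_l)]_{i,l=1,2}\big|=C|z|^{-2}+O(|z|^{-3}),$$
where $C=\big|\operatorname{Im}(u(b_1)\overline{u(b_2)})\operatorname{Im}(v(w_1)\overline{v(w_2)})\big|>0$.

Take $x\in\Lambda$ with $|x|>|y|$, and sum (6.1) over the $N$ steps from $Nx$ to $N(x+y)$. This gives
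$$-2\operatorname{Re}\int_0^1\frac{y\,dt}{x+ty}=2Nm_1-4\operatorname{Re}\int_0^1\frac{\lambda_1\,dt}{x+ty}+o(1).$$
Hence $m_1=0$. Since $x$ is arbitrary, $\lambda_1=y/2$. ∎

### Integration

By the lemma, one lattice step of $z_j$ changes $T-U$ by $O(R_j^{-2+\varepsilon})$.

Consider two positions for $z_j$, each at distance at least $R$ from the other points. Join them by a segment, with detours around the discs of radius $R/3$ about the other points. Along a lattice path following this curve, $\sum R_j^{-2+\varepsilon}\lesssim R^{-1+\varepsilon}$.

Any two configurations with separation at least $R$ are connected by $2n$ such moves, through a third configuration far from both. So $T-U=\log C(q_1,\dots,q_n)+O(R^{-1+\varepsilon})$ for a constant $C(q_1,\dots,q_n)>0$, symmetric in its arguments.

Now let $D_j$ be arbitrary defects of charges $q_j$, and put $r(D_j)=r(D_j|D^{q_j})$. Use (4.8) to replace all the $D^{q_j}$ by the $D_j$ at once. The resulting determinant has fixed size and one diagonal block for each $j$. After conjugation by $\rho$, its off-diagonal blocks are $O(R^{-1+\varepsilon})$ by (4.5). By Proposition 5.1, its diagonal blocks are bounded and have absolute determinants $r(D_j)+O(1/R)$. Therefore
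$$\tau\Big(\bigcup_j(D_j+z_j)\Big)=\Big(C(q_1,\dots,q_n)\prod_jr(D_j)+O(R^{-1+\varepsilon})\Big)e^{U(z)}.\tag{6.2}$$

### Factorization of the constant

Fix a large $y\in\Lambda$ and let $D_y=D^q\cup(D^{q'}+y)$. Complete it to a neutral configuration, and send the other defects far from $D_y$ and from each other. Apply (6.2) twice, counting $D_y$ first as one defect and then as two. We get
$$C(q+q',q_3,\dots)\,r(D_y)=\big(C(q,q',q_3,\dots)+O(|y|^{-1+\varepsilon})\big)|y|^{qq'/2}.$$
Hence the ratio
$$\kappa(q,q')=\frac{C(q,q',q_3,\dots)}{C(q+q',q_3,\dots)}=\lim_{y\to\infty}r(D_y)\,|y|^{-qq'/2}$$
does not depend on the other charges. Clearly $\kappa(q,0)=1$. Merging three charges in two orders gives
$$\kappa(q,q')\,\kappa(q+q',1)=\kappa(q',1)\,\kappa(q,q'+1).$$

Define $c_0=1$ and $c_{q+1}=c_q/\kappa(q,1)$ for $q\in\mathbb Z$. Induction on $q'$ gives $\kappa(q,q')=c_qc_{q'}/c_{q+q'}$. Since $C(0)=1$, merging all the charges gives
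$$C(q_1,\dots,q_n)=\prod_jc_{q_j}.$$

### Proof of Theorem 1, except the positivity criterion

Define
$$\omega(Q)=c_{q(Q)}\,r(D_Q).$$
Thus $\omega(Q)>0$ exactly when $D_Q$ is regular. For neutral $Q$ we have $\omega(Q)=\tau(D_Q)$, so Lemma 3.1 gives part 1. For total charge zero, part 2 is (6.2).

For any $Q$ of charge $q$, (6.2) also gives
$$\omega(Q)\,c_{-q}=\lim_{z_0\to\infty}|z_0|^{q^2/2}\,\tau\big(D_Q\cup(D^{-q}+z_0)\big).\tag{6.3}$$
So $\omega$ is translation invariant. Now take $Q=\bigcup(Q_j+z_j)$ and estimate the right side of (6.3) by (6.2) with $n+1$ defects. The error is uniform in $z_0$, so part 2 follows for every total charge.

Finally, let $Q^q$ be the vertex set of $D^q$. Apply the inequality of Lemma 3.1 to $D^q\cup(D^{-q}+z_0)$ and let $z_0\to\infty$. This gives
$$\omega(Q^q)\,\omega(Q^{-q})\ge c_qc_{-q}>0,$$
which is the first assertion of part 3. ∎

## 7. The field

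### The measures

Given $Q$, choose $Q^*$ of opposite charge with $\omega(Q^*)>0$. Remove $Q\cup(Q^*+z)$ from $T_N$, and let first $N\to\infty$ and then $z\to\infty$. Counting the matchings that contain given disjoint edges of $\Gamma\setminus Q$, and using Theorem 1, we obtain
$$\omega(Q)\ge\omega(Q\cup e_1\cup\dots\cup e_m)\prod_i\nu(e_i).\tag{7.1}$$
If $\omega(Q)>0$, the same limit shows that the dimer measures converge to a measure $\mu_Q$ satisfying (1.1).

Let $D=D_Q$ be regular. Multiply the weights of distinct edges $e_i=w_ib_i$ by numbers $t_i>0$, and let $M_t$ be the resulting change in $K_D$. For neutral $Q$, the proofs of Lemma 3.1 and (4.8) give
$$\mathbb E\prod_it_i^{1_{\mathfrak m}(e_i)}=|\det(I+G_DM_t)|.$$
Proposition 5.1 extends this to any charge, by letting $z\to\infty$. The determinant never vanishes for $t_i>0$ and equals $1$ at $t=1$, so it is positive. Comparing coefficients gives
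$$\mu_Q(e_1,\dots,e_m\in\mathfrak m)=\det\big[K_D(w_i,b_i)\,G_D(b_i,w_l)\big]_{i,l}.\tag{7.2}$$

### Proof of Theorem 3

*Part 1.* By (4.7), $S=G_D+G_DE$. Suppose $d(b),d(w)\ge r$. Then
$$|\tilde G_D-\tilde S|(b,w)\lesssim\sum_{w'}\frac{\langle b-w'\rangle^{-1+\varepsilon}\,d(w')^{-2}}{d(w)+|w-w'|}\lesssim r^{-2+2\varepsilon}.\tag{7.3}$$
For the last bound, use $d(w')\ge r/2$ when $|b-w'|\le r/2$, and use (4.1) otherwise.

Put $\vartheta(wb)=K(w,b)u(b)v(w)$. For an edge $e=wb$, formula (4.3) gives
$$K_D(w,b)S(b,w)=p(e)+\operatorname{Re}\Big(\vartheta(e)\frac{g'(w)}{g(w)}\Big)+O(d(w)^{-2}).$$
With (7.2) and (7.3), this proves part 1.

*Part 2.* Put $\vartheta'(wb)=K(w,b)u(b)\overline{v(w)}$. We claim that if $\gamma$ is a dual path of length $O(L)$, and $|F|+L|\nabla F|\le A$ near $\gamma$, then
$$\int_\gamma F\vartheta=\frac1{\pi i}\int_\gamma F\,dz+O(A),\qquad\int_\gamma F\vartheta'=O(A).\tag{7.4}$$

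By (2.2), both $\vartheta$ and $\vartheta'$ are divergence-free, so they have primitives on the faces. The flow $\vartheta$ is periodic, and $\vartheta'$ is multiplied by a unitary character under translations. So the primitives have the forms $sz+t\bar z+O(1)$ and $s'z+t'\bar z+O(1)$. (For a nontrivial character, the primitive can be chosen quasi-periodic and is bounded.) By summation by parts, it suffices to show that $s=1/(\pi i)$ and $t=s'=t'=0$.

If $K^T\psi=0$, the flux of $K(w,b)\psi(w)f(b)$ through a counterclockwise loop equals the sum of $\psi\,Kf$ inside the loop. Apply this on a circle of radius $L$.

- With $f=zu+u'$ and $\psi=v$ we get $t\oint z\,d\bar z=O(L)$, so $t=0$.
- With the same $f$ and $\psi=\bar v$ we get $t'=0$.
- With $f=u$ and $\psi=\overline{zv+v'}$ we get $s'=0$.
- With $f=K^{-1}(\cdot,w_1)$ and $\psi=v$, (2.3) gives $v(w_1)=\pi i\,s\,v(w_1)$.

This proves (7.4). Part 2 follows by summing part 1 along the path.

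For the hexagonal lattice, $T_1$ has a single face, so the primitive of $\vartheta$ is exactly linear. Hence $\pi\vartheta(wb)$ is the unit vector from $w$ to $b$. Summing part 1 over the three edges at $w$, each multiplied by its unit vector, gives (1.2).

*Part 3.* We follow Kenyon's moment method [K2]. Join the pairs $x_i,y_i$ by disjoint smooth arcs avoiding the $\zeta_j$. By (7.2), the moment is a signed sum, over one edge on each dilated arc, of the determinant in (7.2) with its diagonal set to zero.

By (7.3), (4.3) and (2.3), we may replace $G_D(b_i,w_l)$ by
$$\operatorname{Re}\frac{u(b_i)v(w_l)\,g(b_i)}{g(w_l)(b_i-w_l)},$$
at a total cost of $O(L^{-1+\varepsilon})$. Expand each real part as half the sum of two conjugates. Each edge then carries one of $\vartheta,\bar\vartheta,\vartheta',\bar\vartheta'$. By (7.4), the terms containing $\vartheta'$ or $\bar\vartheta'$ tend to zero.

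In the remaining terms, each cycle of the permutation is entirely holomorphic or entirely antiholomorphic, and the factors $g$ cancel around it. For three or more points, the sum of $\prod(z_i-z_{i+1})^{-1}$ over all cyclic orders is zero. So only pairings survive. Each pair contributes
$$-\frac1{2\pi^2}\operatorname{Re}\iint\frac{dz\,dz'}{(z-z')^2}.$$
This is Wick's formula with the stated covariance. ∎

## 8. Positivity

We now finish part 3 of Theorem 1. If $\omega(Q)>0$, then $\mu_Q$ exists, so $\Gamma\setminus Q$ has a perfect matching.

Conversely, let the model be nondegenerate and let $\mathfrak m_0$ be a perfect matching of $\Gamma\setminus Q$. Choose $Q'$ with $q(Q')=q(Q)$ and $\omega(Q')>0$. Let $\mathfrak m$ have law $\mu_{Q'}$, with edge probabilities $p'$. We glue $\mathfrak m_0$ to $\mathfrak m$ by truncating height functions, a device familiar from [CKP]. For a function $h$ on faces, let $\nabla h(e)$ be its increment across $e$ with the white endpoint on the left.

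**Two height functions.** Put $\delta=\frac12\min p$. By Theorem 3, $p'\ge\delta$ on all but finitely many edges. The flow $1_{\mathfrak m_0}-p'$ has finitely supported divergence with total zero. So there are a finite edge set $\Delta$ and a function $h_0$ such that
$$1_{\mathfrak m_0}-p'=\nabla h_0\quad\text{and}\quad p'\ge\delta\qquad\text{off }\Delta.$$

The flow $1_{\mathfrak m}-p'$ is divergence-free. It therefore equals $\nabla h$, where $h$ is centred and vanishes at a base face. By (7.2) and (4.5), two edges at distance $r$ have covariance $O(\langle r\rangle^{-3/2})$. Hence $\operatorname{Var}h(x)=O(\langle x\rangle)$. Since $|\nabla h|\le1$, Chebyshev's inequality on a finite net shows that $L^{-1}\max_{|x|\le3L}|h(x)|\to0$ in probability.

**Gluing.** Put
$$\psi_0(x)=(A-\delta'|x|)_+,\qquad\psi(x)=\delta'(|x|-L)_+,$$
with $\delta'>0$ so small that $|\nabla\psi_0|,|\nabla\psi|\le\delta$. Choose $A$ so that $\psi_0\ge|h_0|$ on the faces adjacent to $\Delta$. Then take $L$ much larger than $A/\delta'$.

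With positive probability, $|h|\le\psi$ on all faces near the circle $|x|=2L$. Work on this event. Let $h_0^*$ be the median of $-\psi_0,h_0,\psi_0$. Let $h^*$ be the median of $-\psi,h,\psi$ inside the circle, and let $h^*=h$ outside it. Define
$$J=1_{\mathfrak m_0}+\nabla(h_0^*-h_0+h^*).$$

This flow has the same divergence as $1_{\mathfrak m_0}$, and it equals $1_{\mathfrak m_0}$ on $\Delta$. Off $\Delta$ it equals $p'+\nabla h_0^*+\nabla h^*$, and on each edge at most one of these two gradients is nonzero.

Off $\Delta$, the inequality $\nabla(\cdot)\ge-p'$ holds for $h_0$, $h$, $\pm\psi_0$ and $\pm\psi$. It is preserved by maxima and minima. So $J\ge0$. Thus $J$ is a fractional perfect matching of $\Gamma\setminus Q$, and it equals $1_{\mathfrak m}$ outside a bounded set.

**Conclusion.** Let $V$ consist of $Q'$ and the endpoints of all edges of $\mathfrak m$ that meet a sufficiently large disc. By (1.1), $\omega(V)>0$ almost surely.

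The flow $J$ restricts to a fractional perfect matching of the finite bipartite graph induced on $V\setminus Q$. By Hall's theorem, that graph has a perfect matching. Now (7.1) gives $\omega(Q)>0$. ∎

*Proof of Corollary 2.* Let $X$ be a nonempty finite set of vertices of one colour, and let $Y$ be its set of neighbours. Summing $p$ over the edges at $X$ gives $|X|\le|Y|$. Since $p>0$, equality would make $X\cup Y$ a finite component of $\Gamma$. So $|Y|\ge|X|+1$.

Hall's condition therefore holds for both colours after any one vertex is deleted. The remaining graph is locally finite, so it has a perfect matching. Apply Theorem 1. ∎

## 9. Triangular holes

*Proof of Theorem 4.* By reflection symmetry and the uniqueness of $\omega$, the two orientations of $\triangle_k$ have the same value. By Theorem 1, it is enough to compute the correlation of two opposite triangles along one line. As in [H], this leads to a Toeplitz determinant.

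Let $e_j=w_jb_j$, $j\in\mathbb Z$, be the edges crossing a vertical line of the triangular lattice. Let $\chi$ be the indicator of the arc of the unit circle from $t_1=e^{2\pi i/3}$ to $t_2=e^{4\pi i/3}$. With $P=1+e^{ik_1}+e^{ik_2}$, one integration shows that $K^{-1}(b_j,w_l)$ is the Fourier coefficient $\chi_{j-l}$ (see [K1]). For large $n$ let
$$Q_n=\{b_1,\dots,b_k\}\cup\{w_{n+1},\dots,w_{n+k}\}.$$
Forced lozenges extend these two rows to opposite triangles of side $k$. Hence
$$\omega(Q_n)\sim\omega(\triangle_k)^2\,n^{-k^2/2}.$$

Draw the pendant edges in the faces along the line. We may then take $\sigma=(-1)^k$ on $e_{k+1},\dots,e_n$, and $\sigma=1$ on all other edges disjoint from $Q_n$.

*Odd $k$.* A Schur complement gives
$$\omega(Q_n)=2^{-k}\Big|\det\big[\delta_{jl}-2\chi_{j-l}\big]_{1\le j\le n,\ k<l\le n+k}\Big|.$$
This is the $n\times n$ Toeplitz determinant with symbol $t^k(1-2\chi)$. Up to a constant of modulus one, that symbol is the product of pure jumps $(-t/t_1)^\beta(-t/t_2)^\beta$ with $\beta=k/2$.

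Ehrhardt's Fisher–Hartwig theorem ([E]; see [DIK, Theorem 1.1]) applies, because the two jump parameters are equal and are not integers. It states that the determinant has modulus asymptotic to
$$n^{-2\beta^2}\,|t_1-t_2|^{2\beta^2}\,\big(\mathsf G(1+\beta)\,\mathsf G(1-\beta)\big)^2.$$
Here $|t_1-t_2|=\sqrt3$. The reflection formula for the gamma function gives $|\mathsf G(1-\beta)|=\pi^{-\beta}\mathsf G(1+\beta)$. Therefore
$$\omega(\triangle_k)^2=3^{k^2/4}(2\pi)^{-k}\,\mathsf G(1+k/2)^4.$$

*Even $k=2s$.* Now $\omega(Q_n)$ is the absolute value of the $k\times k$ Toeplitz determinant with symbol $t^n\chi$. By Heine's formula, this determinant is
$$\frac1{k!}\int_{[2\pi/3,\,4\pi/3]^k}\prod_{j<l}|e^{i\theta_j}-e^{i\theta_l}|^2\prod_je^{in\theta_j}\frac{d\theta_j}{2\pi}.$$
For large $n$ the integrand is a polynomial in the $e^{i\theta_j}$, divisible by each of them. So each contour can be deformed onto the two radii ending at $t_1$ and $t_2$.

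The term with $m$ variables on the first radius has order $n^{-m^2-(k-m)^2}$, so $m=s$ dominates. The Laguerre integral
$$\int_{\mathbb R_+^s}\prod_{j<l}(x_j-x_l)^2\,e^{-\sum x_j}\,dx=s!\,\mathsf G(s+1)^2$$
then gives $\omega(Q_n)\sim3^{s^2}(2\pi)^{-k}\,\mathsf G(s+1)^4\,n^{-2s^2}$. This is the same formula. ∎

## References

- [C1] M. Ciucu, *A random tiling model for two dimensional electrostatics*, Mem. Amer. Math. Soc. 178 (2005), no. 839.
- [C2] M. Ciucu, *The scaling limit of the correlation of holes on the triangular lattice with periodic boundary conditions*, Mem. Amer. Math. Soc. 199 (2009), no. 935.
- [C3] M. Ciucu, *Dimer packings with gaps and electrostatics*, Proc. Natl. Acad. Sci. USA 105 (2008), 2766–2772.
- [C4] M. Ciucu, *The emergence of the electrostatic field as a Feynman sum in random tilings with holes*, Trans. Amer. Math. Soc. 362 (2010), 4921–4954.
- [C5] M. Ciucu, *The interaction of collinear gaps of arbitrary charge in a two dimensional dimer system*, Comm. Math. Phys. 330 (2014).
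- [C6] M. Ciucu, *Gaps in dimer systems on doubly periodic planar bipartite graphs*, Proc. Amer. Math. Soc. 145 (2017), 4931–4944.
- [C7] M. Ciucu, *The effect of microscopic gap displacement on the correlation of gaps in dimer systems*, arXiv:2012.03770.
- [C8] M. Ciucu, *Round Aztec windows, a dual of the Aztec diamond theorem and a curious symmetry of the correlation of diagonal slits*, arXiv:2508.06451.
- [CF] M. Ciucu and I. Fischer, *Lozenge tilings of hexagons with removed core and satellites*, arXiv:1910.11004.
- [CKP] H. Cohn, R. Kenyon and J. Propp, *A variational principle for domino tilings*, J. Amer. Math. Soc. 14 (2001), 297–346.
- [D] J. Dubédat, *Dimers and families of Cauchy–Riemann operators I*, J. Amer. Math. Soc. 28 (2015).
- [DIK] P. Deift, A. Its and I. Krasovsky, *Asymptotics of Toeplitz, Hankel, and Toeplitz+Hankel determinants with Fisher–Hartwig singularities*, Ann. of Math. 174 (2011).
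- [E] T. Ehrhardt, *A status report on the asymptotic behavior of Toeplitz determinants with Fisher–Hartwig singularities*, Oper. Theory Adv. Appl. 124 (2001).
- [FS] M. E. Fisher and J. Stephenson, *Statistical mechanics of dimers on a plane lattice II*, Phys. Rev. 132 (1963), 1411–1431.
- [G] T. Gilmore, *Interactions between interleaving holes in a sea of unit rhombi*, arXiv:1601.01965.
- [H] R. E. Hartwig, *Monomer pair correlations*, J. Math. Phys. 7 (1966).
- [K1] R. Kenyon, *Local statistics of lattice dimers*, Ann. Inst. H. Poincaré Probab. Statist. 33 (1997), 591–618.
- [K2] R. Kenyon, *Dominos and the Gaussian free field*, Ann. Probab. 29 (2001).
- [KOS] R. Kenyon, A. Okounkov and S. Sheffield, *Dimers and amoebae*, Ann. of Math. 163 (2006), 1019–1056.
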